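\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\jp}{\langle p\rangle}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\sech}{sech}

\title[Acceleration by time-dependent wells and lattices]{Acceleration of a quantum particle by time-dependent wells and lattices: the sharp rate $t/\log t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Schr\"odinger's equation on the line with a potential which is smooth in space, is either square integrable or periodic, and depends on time in an arbitrary bounded way. Such a potential can accelerate a classical particle uniformly for all time, and the standard estimate for the quantum problem likewise allows the $H^\sigma$ norm to grow like $t^\sigma$. We prove that this rate is never attained and that the maximal growth rate of the momentum is $t/\log t$. In the square integrable case the propagator has norm $O((t/\log t)^\sigma)$ on $H^\sigma$ for every $\sigma>0$. In the periodic case the momentum is $O(t/\log t)$ in probability. Both bounds are attained by wavepackets carried by a slowly accelerating potential. It follows that no driving of a well or a lattice can hold any part of a state against a constant force. In particular, periodically driven Stark and Wannier--Stark Hamiltonians have no Floquet bound states. The proof combines a sum rule of Landau--Zener type with a multiscale count of level crossings in momentum space.
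\end{abstract}

\maketitle
\tableofcontents

\subsection*{Notation and conventions}
\begin{itemize}
\item The momentum operator is $p=-i\partial_x$, and $\jp=(1+p^2)^{1/2}$. We use the norm $\|\psi\|_{H^\sigma}=\|\jp^\sigma\psi\|$ and the unitary Fourier transform $\psi\mapsto\hat\psi$.
\item Projections are orthogonal, and $E^\perp=1-E$. For $\kappa\in\R$ we write $Q_\kappa=\one(p>\kappa)$.
\item On $\ell^2(\Z)$, the operator $\n$ is multiplication by the index $n$.
\item $|S|$ is the Lebesgue measure of $S\subset\R$. Logarithms are natural.
\item The constants $c,C>0$ may change from line to line. They never depend on time or on the quasi-momentum.
\end{itemize}

\section{Introduction}

This paper concerns the long-time behavior of solutions $\psi:[0,\infty)\times\R\to\mathbb{C}$ of
\begin{equation}\label{eq:main}
 i\partial_t\psi=-\tfrac12\partial_x^2\psi+V(t,x)\psi,\qquad \psi(0,x)=\psi_0(x).
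\end{equation}
The potential $V$ is real and has bounded $x$-derivatives. No regularity, periodicity or decay in $t$ is assumed. We treat square integrable potentials, which model an optical tweezer or a moving nucleus, and spatially periodic potentials, which model a driven optical lattice or a crystal in a time-dependent field.

We ask how fast such a potential can accelerate the particle. Since the force is bounded,
\begin{equation}\label{eq:trivial}
 \|\psi(t)\|_{H^\sigma}\le C(1+t)^\sigma\|\psi_0\|_{H^\sigma},\qquad\sigma>0 .
\end{equation}
In classical mechanics linear growth of the momentum does occur. For $0<a<1$ the lattice $\cos(x-at^2/2)$ carries an open set of orbits along with momentum $at+O(1)$. A quantum particle tunnels out of this lattice. However, the depth, shape and motion of the potential are all at our disposal, and one might hope to choose them so that the tunnelling amplitudes cancel.

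We show that this is impossible, and that the best achievable rate is $t/\log t$. An equivalent question, in a uniformly accelerated frame, is whether driving can prevent field ionization of a well or Zener breakdown of a lattice. We show that it cannot.

\subsection{Statement of results}

The following two hypotheses are in force everywhere.

\begin{assumption}[Regularity in space]\label{as:smooth}
$V$ is real, jointly measurable and smooth in $x$, and $M_k:=\sup_{t,x}|\partial_x^kV(t,x)|<\infty$ for every $k\ge0$.
\end{assumption}

\begin{assumption}[Well or lattice]\label{as:class}
One of the following holds:
\begin{itemize}
\item[(W)] $\sup_t\|V(t,\cdot)\|_{L^2(\R)}<\infty$;
\item[(L)] $V(t,x+2\pi)=V(t,x)$ for all $t,x$.
\end{itemize}
\end{assumption}

Case (W) does not restrict where the potential is located, how fast it moves, or into how many pieces it splits. We denote the propagator of \eqref{eq:main} by $U(t,s)$.

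\begin{theorem}[Upper bound]\label{th:upper}
Let Assumptions \ref{as:smooth} and \ref{as:class} hold, and let $\sigma>0$.
\begin{enumerate}
\item In case {\rm(W)} there is a constant $C$ such that
\begin{equation}\label{eq:upperW}
 \|U(t,0)\|_{H^\sigma\to H^\sigma}\le C\Big(\frac{t}{\log t}\Big)^{\sigma},\qquad t\ge2 .
\end{equation}
\item In case {\rm(L)}, for each Schwartz function $\psi_0$ there is a constant $C$ such that
\begin{equation}\label{eq:upperL}
 \|\psi(t)\|_{H^\sigma}\le C\,\frac{t^\sigma}{(\log t)^{\min(\sigma,1/2)}},\qquad t\ge2 .
\end{equation}
For every $\psi_0\in H^\sigma$ we have $\|\psi(t)\|_{H^\sigma}=o(t^\sigma)$.
\item In both cases, if $\psi_0\in L^2(\R)$ and $\omega(t)\to\infty$, then
\begin{equation}\label{eq:prob}
 \lim_{t\to\infty}\Big\|\one\Big(|p|>\omega(t)\frac{t}{\log t}\Big)\psi(t)\Big\|=0 .
\end{equation}
\end{enumerate}
\end{theorem}

A potential of fixed shape already attains this rate.

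\begin{theorem}[Lower bound]\label{th:lower}
Let $V_0(x)=-\sech^2x$ or $V_0(x)=\cos x$. There is $X\in C^1([0,\infty))$, with $c\,t/\log t\le\dot X(t)\le C\,t/\log t$ for large $t$, and a nonzero projection $\cP_\infty$ on $L^2(\R)$ with the following property. If $V(t,x)=V_0(x-X(t))$, $\psi_0\in L^2(\R)$ and $\omega(t)\to\infty$, then
\begin{equation}\label{eq:lower}
 \liminf_{t\to\infty}\big\|\one\big(|p-\dot X(t)|\le\omega(t)\big)\psi(t)\big\|\ge\|\cP_\infty\psi_0\| .
\end{equation}
In particular, for all Schwartz data outside a proper closed subspace, and all $\sigma>0$,
\[
 \liminf_{t\to\infty}\,(t/\log t)^{-\sigma}\|\psi(t)\|_{H^\sigma}>0 .
\]
\end{theorem}

\begin{remark}
Thus \eqref{eq:upperW} is optimal for every $\sigma$, \eqref{eq:prob} is optimal in both cases, and \eqref{eq:upperL} is optimal for $\sigma\le1/2$. For lattices and $\sigma>1/2$ we do not determine the best power of the logarithm in \eqref{eq:upperL}. It lies between $1/2$ and $\sigma$.
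\end{remark}

A uniform external force can be absorbed into the time dependence of $V$, with the following result.

\begin{corollary}[Free fall of all states]\label{cor:stark}
Let Assumptions \ref{as:smooth} and \ref{as:class} hold, let $F$ be real and locally integrable, and let $\psi$ solve
\begin{equation}\label{eq:stark}
 i\partial_t\psi=-\tfrac12\partial_x^2\psi+V(t,x)\psi-F(t)x\psi,\qquad\psi(0)\in L^2(\R).
\end{equation}
Then \eqref{eq:prob} holds with $p$ replaced by $p-\int_0^tF$. If $V$ and $F$ are periodic in time with a common period and $F$ has nonzero mean, then the Floquet operator of \eqref{eq:stark} has no eigenvalues.
\end{corollary}

No smallness, commensurability or non-resonance condition is needed here.

\subsection{Bounds on the transfer of momentum}

Theorem \ref{th:upper} is deduced from two finite-time estimates. In case (L) the propagator is a direct integral of propagators $U_\beta(t,s)$, indexed by the quasi-momentum $\beta\in[0,1)$. They act on $\ell^2(\Z)$, where $p=\beta+\n$; see Section \ref{sec:bloch}. A subscript $\beta$ means that a quantity is formed with $U_\beta$ in place of $U$.

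For a time interval $I=[s,t]$ let
\[
 \cW(I)=\int_s^t\!\!\int V(\tau,x)^2\,dx\,d\tau,
\]
where $x$ ranges over $\R$ in case (W) and over one period in case (L). Define
\begin{equation}\label{eq:Gamma}
 b(I,\kappa)=\big\|[Q_\kappa,U(t,s)]\big\|,\qquad
 \Gamma(I)=\int_\R\log\frac1{1-b(I,\kappa)^2}\,d\kappa .
\end{equation}
The number $b(I,\kappa)\in[0,1]$ is the larger of $\|Q_\kappa UQ_\kappa^\perp\|$ and $\|Q_\kappa^\perp UQ_\kappa\|$. It is the largest amplitude with which a state can pass from one side of the momentum $\kappa$ to the other.

\begin{theorem}[Sum rule]\label{th:sum}
For every interval $I$,
\[
 \Gamma(I)\le\tfrac12\cW(I)\quad\text{in case {\rm(W)}},\qquad
 \int_0^1\Gamma_\beta(I)\,d\beta\le\tfrac12\cW(I)\quad\text{in case {\rm(L)}}.
\]
\end{theorem}

\begin{remark}\label{rem:LZ}
In case (W), Theorem \ref{th:sum} gives, for all $\kappa$ and $r>0$,
\[
 1-\|Q_{\kappa+r}U(t,s)Q_\kappa^\perp\|^2\ge e^{-\cW(I)/(2r)} .
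\]
In case (L) the same bound holds for the geometric mean of the left side over $\beta$. For $V=2g\cos(x-at^2/2)$ and $r=a|I|$ the right side is $e^{-2\pi g^2/a}$, the Landau--Zener probability \cite{Ze}.
\end{remark}

When $r$ is proportional to $|I|$, Remark \ref{rem:LZ} shows only that a fixed fraction of the state is lost. It leaves open the possibility that the remainder is accelerated forever, for example by collecting the lost parts and recombining them coherently. Excluding this is the main step of the paper.

Fix $K>0$. Define the \emph{reach} $R(T)=\max(R^+(T),R^-(T))$ by
\[
 R^+(T)=\sup\big\{r>0:\ \|Q_{\kappa+r}U(T,0)Q_\kappa^\perp\|>T^{-K}\text{ for some }\kappa\in\R\big\},
\]
where $\sup\emptyset=0$, and $R^-$ is defined in the same way with $-p$ in place of $p$.

\begin{theorem}[Bound on the reach]\label{th:reach}
There is $T_0$, depending only on $K$ and the constants $M_k$, such that for $T\ge T_0$, in case {\rm(W)},
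\begin{equation}\label{eq:reach}
 R(T)\le104\,\frac{\cW([0,T])}{\log T}+\frac{8T}{(\log T)^2}.
\end{equation}
In case {\rm(L)} the same bound holds for $\int_0^1R_\beta(T)\,d\beta$.
\end{theorem}

\subsection{Discussion and relation to earlier work}

Estimate \eqref{eq:trivial} is an instance of the general commutator bounds of Maspero and Robert \cite{MR}. Those bounds are optimal in their abstract setting, by an example of Delort for the harmonic oscillator \cite{Del}. Improvements are known under further hypotheses on the time dependence. If the time derivatives of $V$ are bounded, the growth on the circle is slower than any power \cite{Ne97,Bo,MR}, with finer bounds in analytic and Denjoy--Carleman classes \cite{Wa,WX}. For Markovian forcing on the circle the energy grows diffusively \cite{EKS}. In Euclidean space, uniform bounds have been obtained for certain wells in rough but restricted motion \cite{BS}, and for classes of potentials localized in a fixed region \cite{So}. We know of no earlier improvement of \eqref{eq:trivial} that is valid for all potentials of class (W) or (L).

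The closest work is that of Denisov \cite{De1,De2,De3}. He studies evolution equations with rough time-dependent potentials, for almost every value of a parameter in front of the dispersive term. The use of determinants which are holomorphic in such a parameter, and of the resulting trace formulas, is his \cite{De1}. It descends from the trace formulas of Zakharov and Faddeev \cite{ZF}. Our proof of Theorem \ref{th:sum} adapts this method, with the momentum itself as the parameter. For that reason no exceptional set appears in Theorem \ref{th:upper}. The multiscale argument of Section \ref{sec:reach}, which gains the logarithm, is new as far as we know.

For a static potential with two bounded derivatives in a constant field, the spectrum is absolutely continuous \cite{BCD}. The dynamics in a static lattice at high momentum is studied in \cite{ABDN}. Decay rates for particular driven lattices have been computed in the physics literature \cite{GKK,DH}, recently in order to find the limits of momentum transfer in atom interferometers \cite{Ali}. Corollary \ref{cor:stark} and Remark \ref{rem:LZ} apply to all driving protocols at once.

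The proof of Theorem \ref{th:lower} uses known adiabatic techniques. The Bloch function is corrected by repeated application of the reduced resolvent, as in the wavepacket expansions of \cite{CS,WLW}. The expansion is truncated optimally, following Nenciu \cite{Ne93}.

Our upper bounds are one-dimensional. In higher dimensions the determinant in Section \ref{sec:sum} would involve infinitely many transverse momenta, and we do not know whether linear acceleration is possible.

\section{Floquet--Bloch decomposition and elementary bounds}\label{sec:bloch}

For a bounded measurable potential, $U(t,s)$ is defined by the Dyson series relative to the free evolution. By dominated convergence in this series, if uniformly bounded potentials converge strongly as operators at each time, then their propagators converge strongly.

Suppose that $V$ has period $2\pi/h$, and write $V(t,x)=\sum_jV_j(t)e^{ijhx}$. For $k\in\R$ let $U_k(t,s)$ be the propagator on $\ell^2(\Z)$ of
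\begin{equation}\label{eq:fibre}
 \tfrac12(k+h\n)^2+V(t),\qquad V(t)_{nm}=V_{n-m}(t).
\end{equation}
Let $\mathcal{B}$ be any half-open interval of length $h$. The map $\psi\mapsto\psi_k=(\hat\psi(k+hn))_{n\in\Z}$ is unitary from $L^2(\R)$ onto $L^2(\mathcal{B};\ell^2(\Z))$. It turns $U$ into the direct integral of the $U_k$, and $p$ into $k+h\n$. Replacing $k$ by $k+h$ amounts to a shift of the index $n$. Case (L) corresponds to $h=1$ and $\mathcal{B}=[0,1)$.

The next lemma uses only Assumption \ref{as:smooth}. It holds on $L^2(\R)$ and, in case (L), on each fibre, with the same constants.

\begin{lemma}\label{lem:basic}
For $\sigma\ge0$,
\begin{equation}\label{eq:crude}
 \|\jp^\sigma U(t,0)\jp^{-\sigma}\|\le C_\sigma(1+t)^\sigma .
\end{equation}
Let $\theta\in[0,1)$ and $\Pi_n=\one(\theta+n-1<p\le\theta+n)$. Then for every $N$,
\begin{equation}\label{eq:decay}
 \|\Pi_nU(t+1,t)\Pi_m\|\le C_N(1+|n-m|)^{-N}.
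\end{equation}
\end{lemma}

\begin{proof}
For an integer $k\ge1$, the commutator $[p^k,V]$ is a differential operator of order $k-1$ with bounded coefficients. Hence
\[
 \|p^k\psi(t)\|\le\|p^k\psi_0\|+C\int_0^t\|\jp^{k-1}\psi(\tau)\|\,d\tau .
\]
Induction and interpolation give \eqref{eq:crude}.

For \eqref{eq:decay}, consider the norm $\|B\|_*=\sum_j(1+|j|)^N\sup_m\|\Pi_{m+j}B\Pi_m\|$. It is submultiplicative, and multiplication by $e^{i\tau p^2/2}$ does not change it. The block $\Pi_{m+j}V\Pi_m$ depends only on the frequencies of $V$ in $[j-1,j+1]$. A smooth frequency cutoff of $V$ to a neighborhood of this interval has supremum norm $O(|j|^{-N-2})$. So $\sup_t\|V(t)\|_*<\infty$, and the Dyson series converges in this norm.
\end{proof}

\section{Proof of Theorem \ref{th:sum} by analyticity in the momentum}\label{sec:sum}

Both cases follow from the next lemma, which we prove at the end of the section.

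\begin{lemma}\label{lem:sum}
Let $V$ be real, bounded, measurable and $2\pi/h$-periodic in $x$. Put $d(k)=\|[\one(\n>0),U_k(t,s)]\|$. Then
\[
 \int_\R\log\frac1{1-d(k)^2}\,dk\le\frac12\int_s^t\!\!\int_0^{2\pi/h}V^2\,dx\,d\tau .
\]
\end{lemma}

\subsection{Lattices}
Take $h=1$. If $\kappa\in[\beta+n,\beta+n+1)$, a shift of the index gives $b_\beta(I,\kappa)=d(\beta+n)$. So $\int_0^1\Gamma_\beta(I)\,d\beta$ is the integral on the left in Lemma \ref{lem:sum}.

\subsection{Wells}
Let $V^h$ be the $2\pi/h$-periodic extension of the restriction of $V$ to $-\pi/h\le x<\pi/h$. Let $U^h$ and $d^h$ be the corresponding objects. As $h\to0$, $V^h\to V$ boundedly and pointwise, so $U^h(t,s)\to U(t,s)$ strongly.

Fix $\kappa$, and unit vectors $\phi,\psi$ whose Fourier transforms are continuous and compactly supported. Take $\mathcal{B}=(\kappa-h,\kappa]$, so that $Q_\kappa$ acts as $\one(\n>0)$ on every fibre. The numbers $h\|\phi_k\|^2$ and $h\|\psi_k\|^2$ are Riemann sums which tend to $1$ uniformly in $k$. Therefore
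\[
 |\langle\phi,[Q_\kappa,U^h(t,s)]\psi\rangle|\le\int_{\kappa-h}^\kappa d^h(k)\|\phi_k\|\|\psi_k\|\,dk
 =\frac{1+o(1)}h\int_{\kappa-h}^\kappa d^h(k)\,dk .
\]
Such vectors are dense in the unit sphere, so $b(I,\kappa)\le\liminf_{h\to0}h^{-1}\int_{\kappa-h}^\kappa d^h$. The function $z\mapsto-\log(1-z^2)$ is increasing and convex on $[0,1]$. Jensen's inequality, Fatou's lemma and Lemma \ref{lem:sum} now give
\[
 \Gamma(I)\le\liminf_{h\to0}\int_\R\log\frac1{1-d^h(k)^2}\,dk\le\tfrac12\cW(I).
\]
This proves Theorem \ref{th:sum}.

\begin{proof}[Proof of Lemma \ref{lem:sum}]
Denote the double integral of $V^2$ by $\cW$. Replace the matrix $V(t)$ by its compression to $|n|\le\ell$. As $\ell\to\infty$ the propagators converge strongly, and the operator norm is lower semicontinuous under strong limits. By Fatou's lemma it is enough to treat \eqref{eq:fibre} on $\mathbb{C}^{2\ell+1}$, with basis $e_{-\ell},\dots,e_\ell$.

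Let $D(k)$ be the block of $U_k(t,s)$ with indices $n,m\le0$. For real $k$ the matrix $U_k$ is unitary. Both of its off-diagonal blocks then have squared norm $1-s_{\min}^2$, where $s_{\min}$ is the least singular value of $D(k)$. All singular values of $D(k)$ are at most $1$, so
\begin{equation}\label{eq:det}
 1-d(k)^2\ge|\det D(k)|^2 .
\end{equation}

We pass to the exterior power $\bigwedge^{\ell+1}\mathbb{C}^{2\ell+1}$ and put $\Omega=e_{-\ell}\wedge\dots\wedge e_0$. For a Hermitian matrix $B$, let $\tilde B$ be the derivation that it induces on the exterior power, minus the expectation of that derivation in $\Omega$. Put $A=h\tilde\n$, and let $Z(\tau)=\tilde B$ for $B=\frac12h^2\n^2+V(\tau)$. Then $A\Omega=0$ and $A\ge h$ on $\Omega^\perp$. Moreover
\[
 Z(\tau)\Omega=\sum_{m\le0<n}V_{n-m}(\tau)\,\Omega_{nm},\qquad A\Omega_{nm}=h(n-m)\Omega_{nm},
\]
where the orthonormal vectors $\Omega_{nm}$ are obtained from $\Omega$ by replacing $e_m$ with $e_n$.

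For $k\in\mathbb{C}$ solve $i\partial_\tau\Phi=(kA+Z(\tau))\Phi$ with $\Phi(s)=\Omega$, and set $f(k)=\langle\Omega,\Phi(t)\rangle$. This function is entire. For real $k$ we have removed only real scalars from the generator, so $|f(k)|=|\det D(k)|$. Since $\partial_\tau\|\Phi\|^2=2(\operatorname{Im}k)\langle\Phi,A\Phi\rangle$, we have $\|\Phi\|\le1$ and $|f|\le1$ when $\operatorname{Im}k\le0$.

Take $k=-iy$ with $y\to+\infty$, keeping $\ell,s,t$ fixed. Write $\Phi=\varphi\Omega+\Phi^\perp$ with $\Phi^\perp\perp\Omega$. Then
\[
 \varphi(\tau)=1-i\int_s^\tau\langle Z\Omega,\Phi^\perp\rangle\,d\tau',\qquad
 \Phi^\perp(\tau)=-i\int_s^\tau e^{-y(\tau-\tau')A}(Z\Phi)^\perp(\tau')\,d\tau' .
\]
These equations give $\Phi^\perp=O(1/y)$, and then $\Phi=\Omega+O(1/y)$. Substituting this back and using Young's inequality, we obtain
\begin{align*}
 |1-f(-iy)|&\le\sum_{m\le0<n}\ \iint_{s<\tau'<\tau<t}|V_{n-m}(\tau)V_{n-m}(\tau')|\,e^{-yh(n-m)(\tau-\tau')}\,d\tau'd\tau+O(y^{-2})\\
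 &\le\sum_{m\le0<n}\frac{\|V_{n-m}\|_{L^2(s,t)}^2}{yh(n-m)}+O(y^{-2})
 \le\frac{\cW}{4\pi y}+O(y^{-2}).
\end{align*}
The last step uses two facts. At most $j$ pairs $(m,n)$ have $n-m=j$. Also $\cW\ge(4\pi/h)\sum_{j\ge1}\|V_j\|_{L^2(s,t)}^2$, by Parseval's identity and the reality of $V$.

The Poisson inequality for the bounded holomorphic function $f$ reads
\[
 \int_\R\frac{y^2}{k^2+y^2}\log\frac1{|f(k)|^2}\,dk\le-2\pi y\log|f(-iy)|\le\frac{\cW}2+O(1/y).
\]
Let $y\to\infty$, and use monotone convergence and \eqref{eq:det}.
\end{proof}

\section{Proof of Theorem \ref{th:reach} by multiscale analysis}\label{sec:reach}

Until Section \ref{sec:conclusion} we use only Assumption \ref{as:smooth}. We work on $L^2(\R)$ in case (W) and on a single fibre in case (L), and we omit the subscript $\beta$. ``Large $T$'' means larger than a number depending only on $K$ and the $M_k$.

The idea is to count crossings of momentum levels on finer and finer grids of times. When a time interval is subdivided, a level which was crossed is now crossed either at least twice or exactly once. If most levels are crossed exactly once, then whatever is left behind cannot catch up, so the crossing amplitudes multiply. Most of them must then be very close to $1$, which makes $\Gamma$ large. Otherwise the number of crossings nearly doubles, and this can happen only a limited number of times.

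\subsection{Two lemmas on crossings}

The proofs of these lemmas are in Section \ref{sec:lemmas}. The first says that a fast crossing contributes to $\Gamma$ even if its amplitude is very small.

\begin{lemma}\label{lem:fast}
There is $C_1\ge1$ such that the following holds for large $T$. Let $0\le s<t\le T$ be integers. Suppose that $\kappa'-\kappa\ge T^{1/3}$ and $\|Q_{\kappa'}U(t,s)Q_\kappa^\perp\|>T^{-K-2}$. Then
\begin{gather}
 \kappa'-\kappa\le C_1(t-s),\label{eq:cone}\\
 (\kappa'-\kappa)^4\le C_1^4(t-s)^3\sum_{l=s}^{t-1}\int_\kappa^{\kappa'}b([l,l+1],z)^2\,dz .\label{eq:fast}
\end{gather}
\end{lemma}

The second is a statement about projections in an arbitrary Hilbert space.

\begin{lemma}\label{lem:once}
Let $\rho\ge4$ be an integer and $\varepsilon>0$. Let $E_i(y)$, for $0\le i\le\rho$ and $y\in\R$, be projections with $E_i(y')\le E_i(y)$ whenever $y\le y'$. Put $\alpha_i(y)=\|E_i(y)E_{i-1}(y)^\perp\|$. Suppose that $y_-<y_+$ and
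\[
 \|E_\rho(y_+)E_0(y_-)^\perp\|>\rho^3\varepsilon .
\]
Then each $y\in[y_-,y_+]$ has at least one index $i$ with $\alpha_i(y)>\varepsilon$. Let $Y_1$ be the set of $y\in[y_-,y_+]$ which have exactly one such index, and call it $i(y)$.
\begin{enumerate}
\item If $y<y'$ lie in $Y_1$ and $i(y)=i(y')=i$, then $\|E_i(y')E_{i-1}(y)^\perp\|>\varepsilon$.
\item If $y_1,\dots,y_q\in Y_1$ have distinct indices, then $\prod_{k=1}^q\alpha_{i(y_k)}(y_k)\ge\varepsilon$.
\end{enumerate}
\end{lemma}

\subsection{Choice of scales}

Let $T=2^\nu$ be a large power of two. Put $L=\log T$, $J=\lceil20\log L\rceil$ and $\eta=1/(JL^2)$. For $1\le j\le J$ let $\rho_j=2^{\lfloor\nu/(4j^2)\rfloor}$. For $0\le j\le J$ define a mesh, a threshold and a slope by
\[
 \delta_j=\frac{T}{\rho_1\cdots\rho_j},\qquad
 \varepsilon_j=\frac{T^{-K}}{(\rho_1\cdots\rho_j)^3},\qquad
 v_j=\frac2{L^2}-j\eta .
\]
Since $\sum1/(4j^2)<1/2$, each $\delta_j$ is an integer and, for large $T$,
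\begin{equation}\label{eq:scales}
 \delta_j\ge T^{1/2},\qquad\varepsilon_j\ge T^{-K-2},\qquad v_j\ge L^{-2},\qquad v_j\delta_j\ge T^{1/3}.
\end{equation}
We also have $\log\rho_j\ge L/(4j^2)-\log2$ and $J=O(\log L)$. So for large $T$ and $1\le j\le J$,
\begin{equation}\label{eq:rho}
 \rho_j^{1/2}\ge8C_1(K+2)JL^3,\qquad\log\big(\tfrac12\rho_j^{1/2}\big)\ge\frac{L}{9j^2}.
\end{equation}

Let $\cD_j$ be the partition of $[0,T]$ into intervals of length $\delta_j$, and put
\[
 \Gamma^{(j)}=\sum_{I\in\cD_j}\Gamma(I),\qquad\Gamma^*=\sum_{l=0}^{T-1}\Gamma([l,l+1]).
\]
We will bound $R^+(T)$ by these numbers, so we may assume that they are finite.

At scale $j$, the level $y\in\R$ is the slanted line $\tau\mapsto y+v_j\tau$. For $I=[s,t]\in\cD_j$ define its crossing amplitude and the set of crossed levels by
\[
 a_j(I,y)=\|Q_{y+v_jt}\,U(t,s)\,Q_{y+v_js}^\perp\|,\qquad
 S_j(I)=\{y:a_j(I,y)>\varepsilon_j\}.
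\]
These sets are measurable, because $a_j(I,\cdot)$ is a supremum of countably many measurable functions. The total count of crossings is
\[
 \cN_j=\sum_{I\in\cD_j}|S_j(I)| .
\]

\subsection{Estimates at the coarsest and finest scales}

If $\|Q_{\kappa+r}U(T,0)Q_\kappa^\perp\|>T^{-K}$, then $S_0([0,T])$ contains every $y$ with $\kappa\le y\le\kappa+r-v_0T$. Hence
\begin{equation}\label{eq:top}
 R^+(T)\le\cN_0+2T/L^2 .
\end{equation}

Now let $I=[s,t]\in\cD_j$ and $y\in S_j(I)$. By \eqref{eq:scales} we may apply \eqref{eq:fast}, which gives
\[
 (v_j/C_1)^4\delta_j\le\sum_{l=s}^{t-1}\int_{y+v_js}^{y+v_jt}b([l,l+1],z)^2\,dz .
\]
Integrate over $y\in S_j(I)$. Each $z$ occurs for a set of $y$ of measure at most $v_j\delta_j$. Summing over $I$ and using $b^2\le-\log(1-b^2)$, we get
\begin{equation}\label{eq:bottom}
 \cN_j\le C_1^4v_j^{-3}\,\Gamma^*\le C_1^4L^6\,\Gamma^*,\qquad0\le j\le J .
\end{equation}

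\subsection{Passage from one scale to the next}

We claim that
\begin{equation}\label{eq:step}
 \tfrac74\,\cN_{j-1}\le\cN_j+\frac{9j^2}{L}\,\Gamma^{(j)},\qquad1\le j\le J .
\end{equation}

Fix $I=[s,t]\in\cD_{j-1}$. Write $\rho=\rho_j$, $\varepsilon=\varepsilon_j$ and $\zeta=\rho^{-1/2}$. Let $I_i=[t_{i-1},t_i]$, $1\le i\le\rho$, be the intervals of $\cD_j$ contained in $I$, and set
\[
 E_i(y)=U(t_i,s)^*\,Q_{y+v_jt_i}\,U(t_i,s).
\]
In the notation of Lemma \ref{lem:once}, $\alpha_i(y)=a_j(I_i,y)$.

Let $z\in S_{j-1}(I)$. Since $v_{j-1}=v_j+\eta$ and $\varepsilon_{j-1}=\rho^3\varepsilon$, the hypothesis of Lemma \ref{lem:once} holds with $y_-=z+\eta s$ and $y_+=z+\eta t$. Let $Y(z)$ be the open interval $(y_-,y_+)$, which has length $\eta\delta_{j-1}$. Let $G$ be the union of the intervals $Y(z)$. It contains a translate of $S_{j-1}(I)$, and by the lemma it is covered by the sets $S_j(I_i)$. Thus
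\begin{equation}\label{eq:G}
 |S_{j-1}(I)|\le|G|<\infty .
\end{equation}
We split the points of $G$ which lie in exactly one of the sets $S_j(I_i)$ into two sets. The set $G'$ consists of those with $\alpha_{i(y)}(y)>1-\zeta$, and $G''$ consists of the others. All remaining points of $G$ are covered at least twice, so
\begin{equation}\label{eq:count}
 2|G|\le\sum_{i=1}^\rho|S_j(I_i)|+|G'|+|G''| .
\end{equation}

\subsubsection{Bound on $|G'|$}
Since $v_j>0$, we have $\alpha_i(y)\le b(I_i,y+v_jt_{i-1})$. If $b>1-\zeta$, then $1-b^2<2\zeta$. By \eqref{eq:Gamma}, Chebyshev's inequality and \eqref{eq:rho},
\begin{equation}\label{eq:G1}
 |G'|\le\frac{1}{\log(1/(2\zeta))}\sum_{i=1}^\rho\Gamma(I_i)\le\frac{9j^2}L\sum_{i=1}^\rho\Gamma(I_i).
\end{equation}

\subsubsection{Bound on $|G''|$}
Fix $Y=Y(z)$, and let $q$ be the number of values taken by $i(y)$ on $G''\cap Y$. Lemma \ref{lem:once}(2) gives $(1-\zeta)^q\ge T^{-K-2}$, so
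\[
 q\le(K+2)L\rho^{1/2}.
\]
If two points $y<y'$ of $G''\cap Y$ have the same index $i$, then Lemma \ref{lem:once}(1) gives
\[
 \|Q_{y'+v_jt_i}U(t_i,t_{i-1})Q^\perp_{y+v_jt_{i-1}}\|>\varepsilon .
\]
By \eqref{eq:scales} and \eqref{eq:cone}, this implies $y'-y\le C_1\delta_j$. Using \eqref{eq:rho} we find
\[
 |G''\cap Y|\le qC_1\delta_j\le C_1(K+2)L\rho^{-1/2}\delta_{j-1}\le\tfrac18|Y| .
\]
Any compact subset of $G''$ is covered by finitely many intervals $Y(z)$. In a minimal such cover no point lies in more than two intervals, so their lengths sum to at most $2|G|$. By inner regularity,
\begin{equation}\label{eq:G2}
 |G''|\le\tfrac14|G| .
\end{equation}
Combining \eqref{eq:G}--\eqref{eq:G2} and summing over $I\in\cD_{j-1}$ proves \eqref{eq:step}.

\subsection{Conclusion of the proof}\label{sec:conclusion}

Iterating \eqref{eq:step} gives
\[
 \cN_0\le(4/7)^J\cN_J+\frac9L\sum_{j=1}^Jj^2(4/7)^j\,\Gamma^{(j)} .
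\]
We have $(4/7)^J\le L^{-11}$. By \eqref{eq:top} and \eqref{eq:bottom}, for large $T$,
\begin{equation}\label{eq:final}
 R^+(T)\le\frac{2T}{L^2}+\frac1L\Big(\Gamma^*+9\sum_{j=1}^Jj^2(4/7)^j\,\Gamma^{(j)}\Big).
\end{equation}
The quantity $\cW$ is additive over time intervals. In case (W), Theorem \ref{th:sum} therefore bounds each of $\Gamma^*$ and $\Gamma^{(j)}$ by $\frac12\cW([0,T])$. In case (L) the same is true after integration over $\beta$, because the partitions do not depend on $\beta$. Since $9\sum_{j\ge1}j^2(4/7)^j=308/3<103$, the right side of \eqref{eq:final}, or its integral, is at most
\[
 \frac{2T}{L^2}+\frac{52\,\cW([0,T])}{L}.
\]

If $T$ is not a power of two, set $V=0$ after time $T$ and apply this bound at the power of two in $(T,2T)$. The free evolution commutes with every $Q_\kappa$, so the only change is that $2T$ becomes $4T$. The reflection $x\mapsto-x$ gives the same bound for $R^-$. Adding the two bounds proves \eqref{eq:reach}. \qed

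\subsection{Proofs of the two lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:fast}]
Fix $\theta\in[0,1)$. Let $\Theta=(\theta+\Z)\cap[\kappa,\kappa']$, and let $M$ be the number of its elements, so that $M\ge(\kappa'-\kappa)/2$. Put
\[
 b_l=\max_{z\in\Theta}b([l,l+1],z),\qquad g(p)=\#\{z\in\Theta:z<p\}.
\]
Then $g=0$ for $p\le\kappa$ and $g=M$ for $p>\kappa'$. On the range of the block $\Pi_n$ of Lemma \ref{lem:basic}, $g$ equals a constant $g_n$, and $|g_n-g_m|\le|n-m|$.

Let $K'=2K+6$ and $\lambda=K'(\log T)/M$. For large $T$ we have $\lambda\le T^{-1/4}$. Write $U^{(l)}=U(l+1,l)$. The blocks of $e^{\lambda g}U^{(l)}e^{-\lambda g}-U^{(l)}$ are
\[
 (e^{\lambda(g_n-g_m)}-1)\,\Pi_nU^{(l)}\Pi_m .
\]
For $|n-m|>T^{1/4}$ we bound the scalar factor by $T^{K'}$. By \eqref{eq:decay} with large $N$, these blocks have row and column sums at most $1/T$.

For the other blocks the scalar factor is at most $2\lambda|n-m|$ in modulus. It vanishes unless a point of $\Theta$ separates $\Pi_n$ from $\Pi_m$. In that case $\|\Pi_nU^{(l)}\Pi_m\|\le b_l$, and the geometric mean with \eqref{eq:decay} gives $\|\Pi_nU^{(l)}\Pi_m\|\le Cb_l^{1/2}|n-m|^{-3}$. Schur's test now yields
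\[
 \|e^{\lambda g}U^{(l)}e^{-\lambda g}\|\le1+T^{-1}+C\lambda b_l^{1/2}.
\]
Multiplying these bounds, we obtain
\[
 T^{-K-2}<\|Q_{\kappa'}U(t,s)Q_\kappa^\perp\|\le T^{-K'}\exp\Big(1+C\lambda\sum_{l=s}^{t-1}b_l^{1/2}\Big).
\]
Thus $C\lambda\sum_lb_l^{1/2}\ge(K+3)\log T=\lambda M/2$, and so
\[
 \kappa'-\kappa\le C_1\sum_{l=s}^{t-1}b_l^{1/2}.
\]
Since $b_l\le1$, this gives \eqref{eq:cone}. By H\"older's inequality it also gives
\[
 (\kappa'-\kappa)^4\le C_1^4(t-s)^3\sum_l\sum_{z\in\Theta}b([l,l+1],z)^2 .
\]
Averaging over $\theta$ proves \eqref{eq:fast}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:once}]
For any three projections, $\|E''E^\perp\|\le\|E''E'^\perp\|+\|E'E^\perp\|$. Hence
\begin{equation}\label{eq:triangle}
 \|E_k(y)E_l(y)^\perp\|\le\sum_{l<i\le k}\alpha_i(y),\qquad l\le k .
\end{equation}
Choose a unit vector $\phi$ with $E_0(y_-)\phi=0$ and $\|E_\rho(y_+)\phi\|>\rho^3\varepsilon$. For every $y\in[y_-,y_+]$ we then have $E_0(y)\phi=0$ and $\|E_\rho(y)\phi\|>\rho^3\varepsilon$. Together with \eqref{eq:triangle}, this shows that some $\alpha_i(y)$ exceeds $\varepsilon$.

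For $y\in Y_1$ put $m(y)=\|E_{i(y)}(y)\phi\|$. By \eqref{eq:triangle},
\begin{equation}\label{eq:beforeafter}
 \|E_k(y)\phi\|\le
 \begin{cases}\rho\varepsilon,&k<i(y),\\ m(y)+\rho\varepsilon,&k\ge i(y).\end{cases}
\end{equation}
Taking $k=\rho$ gives
\begin{equation}\label{eq:mlower}
 m(y)\ge(\rho^3-\rho)\varepsilon>\rho\varepsilon .
\end{equation}
Let $y<y'$ lie in $Y_1$, and put $i=i(y')$. Then $\|E_i(y)\phi\|\ge m(y')>\rho\varepsilon$, so $i(y)\le i$ by \eqref{eq:beforeafter}. The index is therefore nondecreasing on $Y_1$.

Suppose that $i(y)=i$. Then $m(y')\le\|E_i(y')E_{i-1}(y)^\perp\|+\|E_{i-1}(y)\phi\|$, and the last term is at most $\rho\varepsilon$. With \eqref{eq:mlower} this proves (1).

Suppose instead that $i(y)<i$. Apply $E_i(y')$ to the decomposition
\[
 \phi=E_{i-1}(y')\phi+E_{i-1}(y)^\perp\phi+E_{i-1}(y')^\perp E_{i-1}(y)\phi .
\]
The first term contributes at most $\rho\varepsilon$, by \eqref{eq:beforeafter}. The second contributes at most $\alpha_i(y)\le\varepsilon$, since $E_i(y')\le E_i(y)$ and $i\ne i(y)$. The third contributes at most $\alpha_i(y')(m(y)+\rho\varepsilon)$. Hence
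\begin{equation}\label{eq:mult}
 m(y')\le\alpha_{i(y')}(y')\,m(y)+3\rho\varepsilon .
\end{equation}

In (2), order the points so that $y_1<\dots<y_q$. Their indices are then strictly increasing, and $q\le\rho$. By \eqref{eq:beforeafter}, $m(y_1)\le\alpha_{i(y_1)}(y_1)+\rho\varepsilon$. Repeated use of \eqref{eq:mult} gives
\[
 m(y_q)\le\prod_{k=1}^q\alpha_{i(y_k)}(y_k)+3\rho^2\varepsilon .
\]
By \eqref{eq:mlower} the product is at least $(\rho^3-3\rho^2-\rho)\varepsilon\ge\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{th:upper} and Corollary \ref{cor:stark}}

\subsection{From the reach to Sobolev norms; proof of assertion (1)}

Take $K=2\sigma+2$. By \eqref{eq:crude} it is enough to consider large $T$. Then \eqref{eq:cone}, applied after extending $V$ by zero to the next integer time, shows that $R(T)\le CT$. We claim that
\begin{equation}\label{eq:reachtosob}
 \|\jp^\sigma U(T,0)\jp^{-\sigma}\|\le C(1+R(T))^\sigma,
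\end{equation}
on $L^2(\R)$ in case (W) and on each fibre in case (L).

Let $r=1+R(T)$. Put $\Delta_0=\one(|p|\le r)$ and $\Delta_j=\one(2^{j-1}r<|p|\le2^jr)$ for $j\ge1$. Let $j\ge i+2$. The definition of $R$ gives $\|\Delta_jU(T,0)\Delta_i\|\le2T^{-K}$. Estimate \eqref{eq:crude} with exponent $K$ bounds the same norm by $CT^K2^{-K(j-i)}$. Taking the geometric mean,
\[
 \|\Delta_jU(T,0)\Delta_i\|\le C2^{-(\sigma+1)(j-i)},\qquad j\ge i+2 .
\]
For $j\le i+1$ we bound this norm by $1$. Let $w=\sum_j2^{\sigma j}\Delta_j$. Schur's test gives $\|wU(T,0)w^{-1}\|\le C$. Since $c\,r^{-\sigma}\jp^\sigma\le w\le C\jp^\sigma$, we obtain \eqref{eq:reachtosob}.

In both cases $\cW([0,T])\le CT$. Assertion (1) now follows from Theorem \ref{th:reach}.

\subsection{Integration over the quasi-momentum; proof of assertions (2) and (3)}

In case (L), a Schwartz function satisfies $\sup_\beta\|\jp^\sigma(\psi_0)_\beta\|<\infty$. By \eqref{eq:reachtosob},
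\[
 \|\psi(T)\|_{H^\sigma}^2\le C\int_0^1(1+R_\beta(T))^{2\sigma}\,d\beta .
\]
For $2\sigma\le1$, Jensen's inequality and Theorem \ref{th:reach} bound the right side by $C(T/\log T)^{2\sigma}$. For $2\sigma>1$ we use $R_\beta(T)\le CT$ and obtain the bound $CT^{2\sigma-1}\cdot T/\log T$. This is \eqref{eq:upperL}. The statement for $\psi_0\in H^\sigma$ follows by density and \eqref{eq:crude}.

For Schwartz data, \eqref{eq:prob} follows from the $H^{1/2}$ bounds and Chebyshev's inequality. It extends to $L^2(\R)$ by density and unitarity. \qed

\subsection{Removal of a uniform force; proof of Corollary \ref{cor:stark}}\label{sec:AH}

We use the Avron--Herbst transformation \cite{AH}. Let $X(0)=\dot X(0)=0$, and write
\begin{equation}\label{eq:AH}
 \psi(t,x)=e^{i\dot X(t)x+i\vartheta(t)}\,u(t,x-X(t)),\qquad\dot\vartheta=-\tfrac12\dot X^2-(\ddot X-F)X .
\end{equation}
A direct computation shows that \eqref{eq:stark} is equivalent to
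\begin{equation}\label{eq:AH2}
 i\partial_tu=-\tfrac12\partial_x^2u+V(t,x+X(t))\,u+(\ddot X-F)\,x\,u .
\end{equation}
Choose $\ddot X=F$. The translated potential satisfies Assumptions \ref{as:smooth} and \ref{as:class}, so \eqref{eq:prob} holds for $u$. The momentum distribution of $\psi$ is that of $u$ shifted by $\int_0^tF$. This proves the first claim.

An eigenfunction of the Floquet operator has the same momentum distribution at all multiples of the period. If $F$ has nonzero mean, then $|\int_0^tF|$ grows linearly, and this contradicts the first claim. \qed

\section{Proof of Theorem \ref{th:lower} by adiabatic transport of wavepackets}

\subsection{Transport at a small constant acceleration}

We first define a projection $\cP(t)$ onto the states carried by the potential $V_0(x-X(t))$.

For $V_0=-\sech^2x$, the operator $H_0=\frac12p^2+V_0$ has spectrum $\{-\frac12\}\cup[0,\infty)$. Its ground state is $\phi_0=2^{-1/2}\sech x$. We let $\cP(t)$ be the projection onto $e^{i\dot X(t)x}\phi_0(x-X(t))$.

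For $V_0=\cos x$, consider $H(k)=\frac12(k+\n)^2+V_0$ on $\ell^2(\Z)$. For real $k$ this is a real Jacobi matrix with compact resolvent and off-diagonal entries $\frac12$. Its eigenvalues are simple, because the Wronskian of two square summable solutions vanishes. Let $e(k)$ be the lowest eigenvalue and $P(k)$ its eigenprojection. We let $\cP(t)$ act on the fibre $\beta$ as
\[
 e^{-i\n X(t)}\,P(\beta-\dot X(t))\,e^{i\n X(t)} .
\]

In both cases $\cP(t)\neq0$. The kinetic energy of the carried states in the moving frame is bounded, so
\begin{equation}\label{eq:carried}
 \|(p-\dot X(t))\cP(t)\|\le C .
\end{equation}
The following lemma is proved in Appendix \ref{app:adiabatic}.

\begin{lemma}\label{lem:adiabatic}
There are $a_0,c_0,C>0$, depending only on $V_0$, such that if $\ddot X=a\in(0,a_0]$ on $(s,t)$, then
\begin{equation}\label{eq:adiabatic}
 \|U(t,s)^*\cP(t)U(t,s)-\cP(s)\|\le C\big(a+(t-s)e^{-c_0/a}\big).
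\end{equation}
\end{lemma}

\subsection{Choice of the trajectory}

Let $\tau_m=\exp(2^m)$ and $\gamma_m=c_02^{-m-2}$, and fix $m_0$ with $\gamma_{m_0}\le a_0$. Define $X\in C^1$ by $X=0$ on $[0,\tau_{m_0}]$ and $\ddot X=\gamma_m$ on $(\tau_m,\tau_{m+1})$ for $m\ge m_0$. On these intervals
\[
 \frac{c_0}{4\log t}\le\ddot X(t)\le\frac{c_0}{2\log t},
\]
so $\dot X(t)$ is comparable to $t/\log t$ for large $t$.

By Lemma \ref{lem:adiabatic}, the projection $U(t,0)^*\cP(t)U(t,0)$ varies on $[\tau_m,\tau_{m+1}]$ by at most $C(\gamma_m+\tau_{m+1}^{-1})$ in norm. These numbers are summable. The projections therefore converge in norm to a projection $\cP_\infty$, which is nonzero. By \eqref{eq:carried},
\[
 \big\|\one\big(|p-\dot X(t)|\le\omega(t)\big)\psi(t)\big\|\ge\|\cP(t)\psi(t)\|-\frac{C\|\psi_0\|}{\omega(t)} .
\]
The right side tends to $\|\cP_\infty\psi_0\|$, which proves \eqref{eq:lower}. Taking $\omega=\dot X/2$ gives the lower bound on the Sobolev norms whenever $\cP_\infty\psi_0\ne0$. \qed

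\appendix

\section{Proof of Lemma \ref{lem:adiabatic}}\label{app:adiabatic}

\subsection{The well}

By \eqref{eq:AH} and \eqref{eq:AH2} with $F=0$, the evolution in the moving frame is generated by $H_0+ax$. Let $g(z)=\max(-\frac18,\min(z,\frac18))$ and $H_a=H_0+g(ax)$. The spectrum of $H_a$ consists of a simple eigenvalue $e_a\in[-\frac58,-\frac38]$ and a subset of $[-\frac18,\infty)$. Since $\|(H_a+\frac12)\phi_0\|\le a\|x\phi_0\|$, the normalized eigenfunction $\phi_a$ can be chosen so that $\|\phi_a-\phi_0\|\le Ca$.

Let $w=\min(|x|,n)/2$. Agmon's identity gives
\[
 \int\big(V_0+g(ax)-e_a-\tfrac12|w'|^2\big)e^{2w}|\phi_a|^2\,dx=-\tfrac12\|(e^w\phi_a)'\|^2\le0 .
\]
The bracket is at least $V_0+\frac18$, and $V_0e^{|x|}$ is bounded. Letting $n\to\infty$, we get $\|e^{|x|/2}\phi_a\|\le C$. Since $g(ax)=ax$ for $|x|\le1/(8a)$,
\[
 \|(H_0+ax-e_a)\phi_a\|\le Ce^{-c_0/a}.
\]
By Duhamel's formula, $\|e^{-i\tau(H_0+ax)}\phi_a-e^{-i\tau e_a}\phi_a\|\le C\tau e^{-c_0/a}$ for $\tau\ge0$. Replacing $\phi_a$ by $\phi_0$ gives \eqref{eq:adiabatic}.

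\subsection{The lattice}

On the fibre $\beta$, conjugation by $e^{i\n X(\tau)}$ turns the generator into $H(k(\tau))$ plus a real scalar. Here $k(\tau)=\beta-\dot X(\tau)$, so $\dot k=-a$.

Let $\chi(k)$ be a real normalized eigenvector for $e(k)$, chosen analytically in $k\in\R$. Write $u\cdot v=\sum_nu_nv_n$. The operators $H(k+1)$ and $H(k)$ are conjugate by the shift. By analytic perturbation theory \cite[Chapter VII]{Ka} and this periodicity, there is $r>0$ such that $e$, $\chi$, $\chi'$ and the reduced resolvent $G$ extend to bounded holomorphic functions on the strip $|\operatorname{Im}k|<r$. There they satisfy
\[
 \chi\cdot\chi=1,\qquad\chi\cdot Gv=0,\qquad(H-e)Gv=v-(\chi\cdot v)\chi .
\]
Define
\[
 \Psi(u)=u'-(\chi\cdot u')u,\qquad u_0=\chi,\qquad u_{n+1}=\chi-iaG\Psi(u_n),
\]
where the prime denotes $\partial_k$. Then $\chi\cdot u_n=1$ and $\chi\cdot\Psi(u_n)=0$, so
\begin{equation}\label{eq:iter}
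 (H-e)u_{n+1}=-ia\Psi(u_n).
\end{equation}

Let $\Lambda\ge1$ and $M=\lfloor r/(2\Lambda a)\rfloor$. For $n\le M$ let $\|\cdot\|_n$ be the supremum norm on the strip $|\operatorname{Im}k|<r-n\Lambda a$. Put $d_n=u_n-u_{n-1}$, and choose $C_0$ independent of $a$ with $\|d_1\|_0\le C_0a$. We claim that for large $\Lambda$ and small $a$,
\begin{equation}\label{eq:geom}
 \|d_n\|_{n-1}\le C_0a\,2^{1-n},\qquad1\le n\le M .
\end{equation}
Suppose that this holds up to $n$. Cauchy's estimate gives $\|d_l'\|_l\le C_02^{1-l}/\Lambda$ for $l\le n$. So $u_l$ and $u_l'$, for $l\le n$, are bounded in $\|\cdot\|_n$ independently of $n$, $\Lambda$ and $a\le1$. Consequently
\begin{equation}\label{eq:Psi}
 \|\Psi(u_n)-\Psi(u_{n-1})\|_n\le C(a+\Lambda^{-1})\,C_02^{1-n}.
\end{equation}
Since $d_{n+1}=-iaG(\Psi(u_n)-\Psi(u_{n-1}))$, the induction closes once $a+\Lambda^{-1}$ is small enough. We fix such a $\Lambda$.

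Let $u=u_M$ and $\mu=e+ia\,\chi\cdot u'$. For real $k$, \eqref{eq:iter}--\eqref{eq:Psi} give $\|u-\chi\|\le Ca$ and
\begin{equation}\label{eq:residual}
 \|-iau'-(H-\mu)u\|=a\|\Psi(u_M)-\Psi(u_{M-1})\|\le C2^{-M}\le Ce^{-c_0/a}.
\end{equation}
Let $P_*(\tau)$ be the projection onto $u(k(\tau))$. Since $i\partial_\tau u(k(\tau))=-iau'$, we have
\[
 i\dot P_*-[H,P_*]=B-B^*,\qquad
 B=\|u\|^{-2}\,\big|P_*^\perp(-iau'-Hu)\big\rangle\big\langle u\big| .
\]
As $P_*^\perp u=0$, \eqref{eq:residual} gives $\|B\|\le Ce^{-c_0/a}$. The projection $P_*$, conjugated by the propagator, therefore changes by at most $C(t-s)e^{-c_0/a}$ on $[s,t]$. Finally $\|P_*-P(k)\|\le Ca$. All constants are uniform in $\beta$, and \eqref{eq:adiabatic} follows. \qed

\end{document}
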